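# Ivrii's conjecture in hyperbolic space and for analytic Euclidean domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that periodic billiard orbits have measure zero in every piecewise smooth domain of constant negative curvature. In positive curvature, almost every periodic orbit has length a multiple of half a great circle. In Euclidean space we prove Ivrii's conjecture for every bounded domain with connected real-analytic boundary, for two large classes of piecewise smooth domains, and for periods at most five in all piecewise smooth domains. All results hold in every dimension.

## 1. Introduction

Let $\Omega$ be a domain of dimension $n\ge2$ with piecewise $C^\infty$ boundary. We consider billiard orbits that reflect transversally at smooth boundary points, and we use Liouville measure on the phase space of the billiard map. Ivrii's conjecture says that for $\Omega\subset\mathbb R^n$ the periodic orbits have measure zero. For smooth bounded domains it implies Weyl's conjecture on the second term of the eigenvalue counting function [Iv].

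**Previous results.**

- For arbitrary smooth Euclidean domains the conjecture was known for period 3 (Rychlik [Ry] and Stojanov [St] in the plane, Vorobets [Vo] in all dimensions), and for period 4 in the plane (Glutsyuk and Kudryashov [GK]).
- For all periods it was known for convex analytic and piecewise concave domains (Vassiliev, see [SV]), for generic domains [PS], and for very general algebraic plane curves (Weinreich [We]).
- Glutsyuk [Gl] treated odd periods for piecewise algebraic plane curves avoiding the isotropic points at infinity.
- Blumen, Kim, Nance and Zharnitsky [BKNZ] proved the analogue for period 3 in the hyperbolic plane and classified the period 3 counterexamples on the sphere. Fierobe [Fi] extended this classification to projective billiards. González [Go] treated all periods in the hyperbolic plane when the walls are geodesic.

**Theorem A.** Let $\Omega$ lie in a Riemannian manifold of constant curvature $\kappa\ne0$. If $\kappa<0$, the periodic orbits have measure zero. If $\kappa>0$, the periodic orbits whose length is not an integer multiple of $\pi/\sqrt\kappa$ have measure zero.

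The exception for $\kappa>0$ is necessary: in an octant of the unit sphere, almost all orbits are periodic of length $\pi$.

Call a smooth point of $\partial\Omega\subset\mathbb R^n$ *algebraic* if some nonzero polynomial, restricted to $\partial\Omega$, vanishes there to infinite order. Call it *flat* if the polynomial can be taken of degree one.

**Theorem B.** For $\Omega\subset\mathbb R^n$, the periodic orbits have measure zero in each of the following cases.

- **(a)** $\Omega$ is bounded and $\partial\Omega$ is a connected real-analytic hypersurface.
- **(b)** Almost every algebraic point of $\partial\Omega$ is flat.
- **(c)** $\partial\Omega$ lies in the zero set of a real polynomial whose top-degree part is not divisible by $|x|^2$.

**Theorem C.** In every piecewise smooth $\Omega\subset\mathbb R^n$, the orbits of period at most five have measure zero.

Closed geodesics in negative curvature are countable, so Ivrii's theorem [Iv] gives the following.

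**Corollary.** Let $\Omega$ be a compact hyperbolic manifold with smooth boundary, or a smooth bounded Euclidean domain as in Theorem B. The number of Dirichlet ($-$) or Neumann ($+$) eigenvalues below $\lambda^2$ is
$$\frac{\omega_n|\Omega|}{(2\pi)^n}\lambda^n\mp\frac{\omega_{n-1}|\partial\Omega|}{4(2\pi)^{n-1}}\lambda^{n-1}+o(\lambda^{n-1}),$$
where $\omega_j$ is the volume of the unit ball in $\mathbb R^j$.

We do not prove the Euclidean conjecture in full. Any counterexample must have period at least six, and its boundary must have a set of positive area of non-flat algebraic points.

**Method.** The length is constant on a family of periodic orbits, while complex null lines have length zero and reflect to null lines. So we try to continue the family until its edges become null. Glutsyuk [Gl] used null orbits for a parity argument with algebraic mirrors, and degenerations to tangent lines appear in [GK, Fi]. The difficulty is that a general mirror need not have any analytic continuation. We replace continuation by extension of valuations. This works because each new mirror is either algebraic over the preceding data or independent of them (Lemma 2).

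## 2. From periodic orbits to differential fields

### Reduction to formal series

Put $m=n-1$. Suppose a set of $k$-periodic points has positive measure, and choose a density point in it. We may require the vertices of its orbit to avoid any given null subset of $\partial\Omega$.

A smooth function vanishing on a set vanishes to infinite order at its density points. So the $k$-th iterate of the billiard map has the Taylor series of the identity. By the first variation formula, the total length $l_1+\dots+l_k$ of the edges has constant Taylor series $L>0$. From now on we replace all functions by their Taylor series in local phase coordinates $\zeta_1,\dots,\zeta_{2m}$.

Develop the orbit into the model space and project centrally to $\mathbb R^n$, with coordinates $x_0,\dots,x_m$. Geodesics become lines and the metric becomes $Q_x/q(x)^2$, where
$$q(x)=1+\kappa|x|^2,\qquad Q_x(\xi)=|\xi|^2+\kappa|x\wedge\xi|^2=q(x)|\xi|^2-\kappa(x\cdot\xi)^2 .$$
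All products are extended complex-bilinearly. The form $Q_x$ is never zero, and it is nondegenerate when $q(x)\ne0$.

Choose the projection so that the vertices $A_0,\dots,A_k$ are finite and $x_0$ is nonconstant on every edge. A line $\ell=(a,b)$ is then parametrized by $t\mapsto(t,at+b)$ and has direction $\xi=(1,a)$. The polynomial $H(\ell)=Q_{(t,at+b)}(\xi)$ does not depend on $t$. If $\ell_j$ is the line of the $j$-th edge and $t_j=x_0(A_j)$, then
$$\frac{\sin^2(\sqrt\kappa\,l_j)}{\kappa}=\frac{(t_j-t_{j-1})^2H(\ell_j)}{q(A_{j-1})\,q(A_j)}.\tag{1}$$
For $\kappa=0$ the left side means $l_j^2$.

### Lines and mirrors

Let $\mathcal U$ be the algebraic closure of the fraction field of $\mathbb C[[\zeta]]$. The partial derivatives extend to $\mathcal U$, with field of constants $\mathbb C$. A *coordinate system* is a $2m$-tuple in $\mathcal U$ with linearly independent differentials.

A *differential field* is a subfield $F\supset\mathbb C$ that contains a coordinate system and is stable under its partial derivatives. By the chain rule it is then stable under those of any coordinate system it contains. Algebraic extensions of $F$ are differential fields. Automorphisms of the algebraic closure $F^{\rm alg}$ over $F$ commute with these derivatives.

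A *line* is a coordinate system $\ell=(a,b)$. A *mirror on* $\ell$ is a point $A=(t,y)\in\mathcal U^n$, with $y=at+b$, such that $\nu\cdot dA=0$ for some nonzero covector $\nu$. The edges and vertices of our orbit are lines and mirrors. The mirror relation reads
$$u\,dt=-\sum_{i=1}^m\nu_i\,(t\,da_i+db_i),\qquad u=\nu\cdot\xi.\tag{2}$$
Hence $u\ne0$, and the components of $dA$ span the same space as the $m$ forms $t\,da_i+db_i$. Being a mirror is equivalent to the equations $D_it=0$, where
$$D_i=\partial_{a_i}-t\,\partial_{b_i}.$$

Choose $m$ coordinates $s$ of $A$ with independent differentials. Then $(s,a)$ is a coordinate system, in which $D_i=\partial/\partial a_i$. The *field of the mirror*, $K$, is generated by $\mathbb C(A)$ and all iterated $s$-derivatives. It depends only on $A$, and we take $\nu\in K^n$. The following facts are immediate.

- The $D_i$ kill $K$, so $a$ is algebraically independent over $K$.
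- $K(a)$ is the smallest differential field containing $\ell$ and $t$.
- If $F$ is a differential field containing $\ell$, so is $FK$. If $t$ is algebraic over $F$, then $FK=F(t)$.

Call the mirror *algebraic* if its coordinates are algebraically dependent over $\mathbb C$, and *transcendental* otherwise. Since $\mathbb C(\ell,t)=\mathbb C(A)(a)$, it is algebraic exactly when $t$ is algebraic over $\mathbb C(\ell)$. For a vertex of our orbit this agrees with the definition in Section 1.

If $q(A)\ne0$ and $\nu$ is not null for $Q_A$, the reflection $\rho\in GL_n(K)$ is defined. The reflected line $\ell'$ passes through $A$ with direction $\xi'=\rho\xi/\mu$, where $\mu$ is the $x_0$-component of $\rho\xi$. We have
$$K(a')=K(a),\qquad \nu\cdot\xi'=-u/\mu,\qquad H(\ell')=H(\ell)/\mu^2.\tag{3}$$

## 3. Independence of mirrors

We use two standard facts [Ko, Ch. II, §1].

- If a subfield $E\subset\mathcal U$ is stable under a set of derivations, then $E$ and their constants in $\mathcal U$ are linearly disjoint over their constants in $E$.
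- (Wronskian criterion.) In a field with commuting derivations, elements are linearly dependent over the constants whenever their vectors of all iterated derivatives are linearly dependent over the field.

**Lemma 1.** Let $A\ne A'$ be mirrors on $\ell$. If $t'$ is algebraic over $K(a)$, then $A'$ is algebraic.

*Proof.* Since $t\ne t'$, the tuple $(s,s')$ is a coordinate system. The derivations $\partial/\partial s'_i$ kill $K$ and preserve $K'$, and their constants in $K'$ are $\mathbb C$. So $K$ and $K'$ are linearly disjoint over $\mathbb C$. As $K'$ is algebraic over $K(a)$, its transcendence degree over $\mathbb C$ is at most $m$. ∎

**Lemma 2.** Let $A$ be a mirror on a line $\ell$ contained in a differential field $F$. If $t$ is transcendental over $F$, then $F^{\rm alg}$ and $K(a)$ are linearly disjoint over $\mathbb C(\ell)$. In particular, $F$ is algebraically closed in $FK$.

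*Proof.* We may assume $F=F^{\rm alg}$. The field $F(t)$ is stable under the $D_i$. Let $C$ be their field of constants in $F(t)$. It suffices to prove $C=\mathbb C(A)$. Indeed, $F(t)$ and $K$ are then linearly disjoint over $\mathbb C(A)$. So $F(t)$ and $K(a)$ are linearly disjoint over $\mathbb C(\ell,t)$, and the assertion follows.

The equality $C=\mathbb C(A)$ is a formal version of the classical fact that a function which is rational on lines is rational. Regard $t$ as an indeterminate. Let $\delta_i$, for $1\le i\le m$, be the derivation of $F(t)$ that equals $\partial_{b_i}$ on $F$ and kills $t$. Put
$$\delta_0=\frac{\partial}{\partial t}-\sum_i a_i\delta_i .$$
These derivations commute with each other and with the $D_j$. The only nontrivial check is $[\delta_0,D_j]=-\delta_j+\delta_j=0$. So they preserve $C$. They are dual to the coordinates $(t,y)$ of $A$, and their common constants in $C$ are $\mathbb C$.

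For $f\in C$ form the Taylor series
$$\hat f(w)=\sum_\beta \frac{\delta^\beta f}{\beta!}\,w^\beta\in C[[w_0,\dots,w_m]].$$
Since $\xi\cdot\delta=\partial/\partial t$, we have $\hat f(\tau\xi)=f(t+\tau)$. This series is rational in $\tau$ and has coefficients in $C(a)$, so it is rational over $C(a)$.

The $a_i$ are algebraically independent over $C$, because $D_ia_j$ is the identity matrix. Substituting $\tau=w_0$ and $a_i=w_i/w_0$ and clearing denominators gives $R\hat f=P$ with $P,R\in C[w]$ and $R\neq0$. As $\hat A=A+w$, this is a linear relation over $C$ among the Taylor series of finitely many elements $A^\beta f$ and $A^\beta$. By the Wronskian criterion these elements are dependent over $\mathbb C$. The coordinates of $A$ are algebraically independent, so $f\in\mathbb C(A)$. ∎

**Corollary 3.** Let $A,A'$ be mirrors on lines contained in $F$. If $t'$ is transcendental over $F$ and algebraic over $FK$, then $FK$ is algebraic over $FK'$.

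*Proof.* Otherwise $t$ is transcendental over $FK'$. Lemma 2 then makes $FK$ and $FK'$ linearly disjoint over $F$, contrary to the hypothesis on $t'$. ∎

## 4. Valuations compatible with differentiation

Valuations $v$ take values in $\mathbb Q$ and are trivial on $\mathbb C$. We write $\mathcal O$ for the valuation ring, $\mathfrak m$ for its maximal ideal, and a bar for residues. The notation $f\sim g$ means $f/g\in1+\mathfrak m$.

A *chart* for $v$ on a differential field $F$ is a coordinate system $(\varepsilon,\eta_1,\dots,\eta_{2m-1})$ in $\mathcal O$, with $v(\varepsilon)=1$, such that every $f\in F^*$ satisfies
$$\frac{\partial_{\eta_i}f}{f}\in\mathcal O,\qquad \frac{\varepsilon\,\partial_\varepsilon f}{f}\equiv v(f)\pmod{\mathfrak m}.\tag{4}$$
This is automatic if $v$ is integer-valued and all the partial derivatives preserve $\mathcal O$.

Given a chart, put $M=\mathcal O\,d\varepsilon+\sum\mathcal O\,d\eta_i$. The $\partial_{\eta_i}$ act on the residue field. Moreover, if $\delta=c\,\partial_\varepsilon+\sum c_i\partial_{\eta_i}$ with $c\ne0$ and all $v(c_i)\ge v(c)$, then
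$$\delta f\sim v(f)\,cf/\varepsilon\qquad\text{whenever } v(f)\ne0.\tag{5}$$

Recall that the *Gauss extension* of $v$ to a purely transcendental extension $F(B)$ assigns to a polynomial the least value of its coefficients. The residues of $B$ are then algebraically independent over the residue field of $F$.

We also use ramification theory in residue characteristic zero ([EP, Ch. 5], [Ra, Ch. X]). Extend a valuation from $F$ to $F^{\rm alg}$, and let $F^{\rm in}$ be the fixed field of the inertia group. Then:

- $F^{\rm in}$ has the same value group as $F$;
- its valuation ring is a direct limit of étale algebras over that of $F$;
- every element of $F^{\rm alg}$ is a finite sum of radicals of elements of $F^{\rm in}$, with distinct values.

**Lemma 4.** Let $F\subset E$ be differential fields, and let $B$ be a transcendence basis of $E/F$. Given a valuation with a chart on $F$, take its Gauss extension to $F(B)$ and then any extension to $E$. If $d\beta\in M$ for all $\beta\in B$, with $M$ formed in $E$, then the chart remains a chart on $E$.

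*Proof.* Property (4) holds on $F^*$ and on $B$. It passes to products, quotients and radicals. It also passes to a sum $f=\sum f_j$ with $v(f)=\min v(f_j)$, because $df/f=\sum(f_j/f)\,df_j/f_j$. So it holds on $F(B)$.

Extend $v$ to $E^{\rm alg}$. The derivations $\partial_{\eta_i}$ and $\varepsilon\partial_\varepsilon$ send the valuation ring of $F(B)$ into $\mathcal O$ and $\mathfrak m$ respectively. Étale algebras have no relative differentials, so the same holds for the valuation ring of $F(B)^{\rm in}$. Every nonzero element of that field is a unit times an element of $F(B)$, so it satisfies (4). Taking radicals and sums gives (4) on $E^{\rm alg}$. ∎

## 5. Null lines: Theorems A and B(c)

Let $N=\{H=0\}\subset\mathbb C^{2m}$ be the variety of null lines. For $\kappa\ne0$ it consists of the lines tangent to the smooth projective quadric $q=0$. It is then irreducible, and $|\xi|^2$ does not vanish identically on it. Note that
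$$\sum_i b_i\,\partial_{b_i}H=2H-2|\xi|^2.\tag{6}$$
In particular $H$ is square-free. This is also clear for $\kappa=0$.

Given a valuation with a chart, call a line $\ell$ *good* if

- $a,b\in\mathcal O^m$, and the $da_i,db_i$ form a basis of $M$;
- $H(\ell)\in\mathfrak m$ and $dH(\ell)\notin\mathfrak mM$.

For a good line, (4) shows that $dH$ is a unit multiple of $d\varepsilon$ modulo $\mathfrak mM$. The $2m-1$ residual derivations $\partial_{\eta_i}$ are independent on $\mathbb C(\bar\ell)$. So $\bar\ell$ is a generic point of a component of $N$.

**Proposition 5.** Let $F$ carry a valuation with a chart, let $\ell$ be a good line in $F$, and let $A$ be a vertex of our orbit on $\ell$. If $\kappa=0$, assume $P(A)=0$ for a polynomial $P$ as in Theorem B(c). Then $v$ extends to $FK$, with the same chart, so that $v$ is trivial on $K$ and the reflected line is good.

*Proof.* We begin with an observation.

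(∗) *If $v$ is trivial on $K$ and $\bar a$ has transcendence degree at least $m-1$ over $\bar K$, then $u$ and $\mu$ are units, and $dK\subset M$.*

Indeed, $\bar\xi$ is then a generic point of a component of the nondegenerate quadric $Q_A=0$ in $\mathbb P^m$. A linear form vanishing on such a component is null. The forms $\nu$ and $dx_0\circ\rho$ are not null, because the metric is positive definite at $\zeta=0$. So $u$ and $\mu$ are units. Now (2) puts the components of $dA$ in $M$, and hence $dK\subset M$.

*Case 1: $t$ is transcendental over $F$.* Let $B$ be a transcendence basis of $K/\mathbb C(A)$. By Lemma 2, $\{t\}\cup B$ is a transcendence basis of $FK/F$. Take the Gauss extension and extend it to $FK$.

The tuple $(\bar A,\bar a)$ has transcendence degree $2m$ and satisfies the nontrivial equation $Q_{\bar A}(1,\bar a)=0$. Therefore $\bar A$ has transcendence degree $m+1$, and $\bar a$ has transcendence degree $m-1$ over it. The residues of $B$ are independent over all of these. So $v$ is trivial on $\mathbb C(A,B)$, hence on $K$, and (∗) applies. By Lemma 4 the chart persists.

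*Case 2: $t$ is algebraic over $F$.* Take any extension of $v$ to $FK=F(t)$. By Lemma 4 the chart persists.

First suppose $v(t)<0$. If $\kappa=0$, the equation $P(A)=0$ shows that the top-degree part of $P$ vanishes at $\bar\xi$. Being real, it is then divisible by $|x|^2$, which is excluded. If $\kappa\ne0$, some $\partial_{b_i}H$ is a unit by (6). Then (5) applies to $t^{-1}D_i$ and contradicts $D_it=0$. So $t\in\mathcal O$.

Next suppose that the nonzero element $f=q(A)$ lies in $\mathfrak m$. Then $\kappa\ne0$, and $\bar A$ is the point where the generic null line touches $q=0$. This is a generic point of that quadric. So for some $m$ coordinates $s$ of $A$, the matrix $(\partial_{\eta_j}s_i)$ has rank $m$ modulo $\mathfrak m$. Since $A$ is a mirror,
$$\frac{df}{f}\wedge ds_1\wedge\dots\wedge ds_m=0.$$
Evaluate this on $\varepsilon\partial_\varepsilon$ and $m$ suitable $\partial_{\eta_j}$. By (4), the result is congruent to $v(f)$ times a unit, a contradiction.

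Thus $Q_{\bar A}$ is nondegenerate. Its null quadric is smooth, so some $D_iH$, say $D_1H$, is a unit. Then $D_1\varepsilon$ is a unit. Since $D_1$ kills $K$, (5) shows that $v$ is trivial on $K$.

For $i\geq2$, the derivations $D_i-(D_i\varepsilon/D_1\varepsilon)D_1$ are $\mathcal O$-combinations of the $\partial_{\eta_j}$. On the residue field they kill $\bar K$ and are dual to $\bar a_2,\dots,\bar a_m$. So (∗) applies in this case too.

*The reflected line.* By (∗), the entries of $a',b'$ lie in $\mathcal O$, and their differentials span a submodule $M'\subset M$. By (3), $\nu\cdot\xi'$ is a unit, so (2) for $\ell'$ gives $dK\subset M'$. Reflecting back gives $M\subset M'$. Finally $H(\ell')=H(\ell)/\mu^2$, so $\ell'$ is good. ∎

**Proof of Theorems A and B(c).** On $\mathbb C(\ell_1)$, let $v$ be the order of vanishing along a component of $N$. Then $H(\ell_1)$ and $2m-1$ suitable line coordinates form a chart, and $\ell_1$ is good. Apply Proposition 5 successively to $A_0,\dots,A_k$. We obtain a valuation that is trivial on every $K_j$ and positive on every $H(\ell_j)$. So the right side of (1) lies in $\mathfrak m$ for all $j$. Extend $v$ to the algebraic closure.

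If $\kappa=0$, every $l_j$ lies in $\mathfrak m$. So the constant $L$ is zero, a contradiction.

If $\kappa\ne0$, put $w_j=\exp(2i\sqrt\kappa\,l_j)$. Then
$$w_j+w_j^{-1}-2=-4\sin^2(\sqrt\kappa\,l_j)\in\mathfrak m,$$
so $w_j\equiv1$. The product of the $w_j$ is the constant $\exp(2i\sqrt\kappa\,L)$, which therefore equals $1$. For $\kappa<0$ this contradicts $L>0$. For $\kappa>0$ it gives $L\in(\pi/\sqrt\kappa)\mathbb Z$, so the periodic orbits with other lengths cannot have positive measure. ∎

## 6. Transcendental mirrors: Theorem B(b)

From now on $\kappa=0$. A vertex may now escape to infinity in a null direction, so we use a different consequence of $L\ne0$.

A *cycle* is a cyclic sequence of lines $\ell_j$, mirrors $A_j$ reflecting $\ell_j$ to $\ell_{j+1}$, and unit vectors $e_j\in\mathcal U^n$ along $\ell_j$ with $e_{j+1}=\rho_je_j$. Its *length* is
$$L=\sum_j e_j\cdot(A_j-A_{j-1}).$$
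It is constant, since $dL=\sum(e_j-e_{j+1})\cdot dA_j=0$. Our orbit is a cycle of positive length. Put $z=\sqrt{H(\ell_1)}$. By (3), every $e_j$ is $z$ times a vector defined over the field generated by the lines and mirror fields. Hence:

(∗∗) *If all $\ell_j$ and $K_j$ lie in a field not containing $z$, then $L=0$.*

We show that transcendental mirrors never create new algebraic elements such as $z$.

**Lemma 6.** Let $A\ne A'$ be mirrors on the same line $\ell$, contained in a differential field $F$. If $t$ and $t'$ are both transcendental over $F$, then $t'$ is transcendental over $FK$.

*Proof.* Suppose not. By Corollary 3, $FK$ and $FK'$ have the same algebraic closure $E$. We let $\ell$ become tangent to the mirror $A$.

Since $dt\ne0$, after renumbering we may take $s=(t,y_1,\dots,y_{m-1})$. Write $y_m=g(s)$ and $\xi^0=(1,a_1,\dots,a_{m-1})$. With $\nu=(-\nabla g,1)$ we have $u=a_m-\nabla g\cdot\xi^0$.

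Let $v$ be the $u$-adic valuation of $K(a)=K(a_1,\dots,a_{m-1})(u)$. It has the chart $(u,s,a_1,\dots,a_{m-1})$, and $da_i,db_i\in M$. Write $\partial$ for the derivative $\partial_{b_m}$ in line coordinates. By (2), $\partial t=-1/u$, and in the chart
$$D_m=\partial_u,\qquad \partial=\frac1u\bigl(c\,\partial_u-\xi^0\cdot\partial_s\bigr),\qquad c=g''(\xi^0,\xi^0).$$
The function $g$ is not affine, so $c$ is a unit. By (5),
$$\partial_uf\sim rf/u,\qquad \partial f\sim rcf/u^2\qquad\text{if } r=v(f)\ne0.\tag{7}$$

*Step 1: $v$ extends to $E$ with the same chart and trivially on $F$.* We first show that $v$ is trivial on $\mathbb C(\ell)$. Otherwise take a nonzero $G\in\mathbb C[a,b]$ of least degree with $v(G)>0$. Since $\partial G\in\mathcal O$, (7) gives $v(G)\ge2$. Hence $D_iG\in\mathfrak m$, that is, $G_{a_i}\equiv tG_{b_i}$. By minimality of the degree, some $G_{b_i}$ is a unit. Differentiate $G(\bar a,\bar b)=0$ in the Kähler differentials of the residue field over $\mathbb C$:
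$$\sum_i\bar G_{b_i}\,(\mathbf dy_i-\bar a_i\,\mathbf dt)=0 .$$
So $t,y$ are algebraically dependent, a contradiction.

Let $B$ be a transcendence basis of $F/\mathbb C(\ell)$. By Lemma 2 it is also one of $E/K(a)$. Take the Gauss extension and extend it to $E$. Then $v$ is trivial on $\mathbb C(\ell)(B)$, hence on $F$. So $dF\subset M$, and Lemma 4 applies. In particular (7) holds on $E$.

*Step 2: there is a transcendental mirror $A^*\ne A$ on $\ell$ with $t^*\in E$ and $v(t^*-t)>0$.* If $v(t'-t)>0$, take $A^*=A'$. Otherwise, by (7), the derivation
$$D'_m=\partial_{a_m}-t'\partial_{b_m}=\partial_u+(t-t')\,\partial$$
lowers every nonzero value by exactly $2-v(t-t')$. It kills $K'$, so $v$ is trivial on $K'$. Therefore $v(t-t')=0$.

The ring $F[K']$ lies in $\mathcal O$ and is stable under $D'_m$, which lowers nonzero values by $2$. So all values on this ring, and hence on $FK'$, are even integers. Since $v(u)=1$, some element $\iota$ of the inertia group of $E/FK'$ moves $u$. As $u=-1/\partial t$, it also moves $t$. Take $A^*=\iota A$.

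*Step 3: $w=t^*-t$ is a $v$-adic limit of elements of $K(a)$.* The equation $D_m^*t^*=0$ reads
$$\mathcal E(w):=\partial_uw+w/u-w\,\partial w=0.$$
With $r=v(w)>0$, (7) gives $(r+1)w/u\sim rcw^2/u^2$. Thus $r=1$ and $w\sim2u/c$.

Now suppose $w=w_0+h$ with $w_0\in K(a)$, $h\ne0$ and $r=v(h)>1$. By (7),
$$-\mathcal E(w_0)=\partial_uh+\frac hu-h\,\partial w_0-w_0\,\partial h-h\,\partial h\sim(r+1-2-2r)\frac hu .$$
So $h\sim u\,\mathcal E(w_0)/(r+1)$, which lies in $K(a)$. Hence $r$ is an integer and the approximation $w_0$ can be improved. Iterating proves the claim.

*Conclusion.* By Step 3, $K(a)(w)$ has the same residue field as $K(a)$. The residues of $B$ are independent over that field, so $B$ is algebraically independent over $K(a)(w)$. But $w$ is algebraic over $K(a)(B)$. It is therefore algebraic over $K(a)$. By Lemma 1 the mirror $A^*$ is algebraic, a contradiction. ∎

**Proposition 7.** Let $\mathbb C(\ell)=F_0\subset\dots\subset F_r=F$, where each $F_{i+1}$ is obtained from $F_i$ by adjoining the field of a mirror on a line in $F_i$. If $A$ is a transcendental mirror on $\ell$, then $F$ is algebraically closed in $FK$.

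*Proof.* If $t$ is transcendental over $F$, use Lemma 2. Otherwise choose $i$ so that $t$ is transcendental over $F_i$ and algebraic over $F_{i+1}$. By Corollary 3, $F_{i+1}$ is algebraic over $F_iK$.

Any conjugate $t'$ of $t$ over $F_{i+1}$ defines a mirror on $\ell$. It is transcendental over $F_i$ and algebraic over $F_iK$. By Lemma 6, $t'=t$. So $t\in F_{i+1}$ and $FK=F$. ∎

**Proof of Theorem B(b).** Choose the density point so that every vertex is flat or non-algebraic. Adjoin $K_1,\dots,K_k$ to $\mathbb C(\ell_1)$ in turn. By (3), the field just before step $j$ is $\mathbb C(\ell_j)K_{j-1}\cdots K_1$, which is a tower as in Proposition 7. A flat mirror adds nothing, since then $t_j\in\mathbb C(\ell_j)$. A transcendental mirror adds no algebraic element. So the final field does not contain $z$, and (∗∗) contradicts $L>0$. ∎

## 7. Analytic boundaries: Theorem B(a)

We use the uniform position theorem [ACGH, Ch. III, §1], applied to a general plane section. For an irreducible hypersurface $V$, the Galois group of $\ell\cap V$ over $\mathbb C(\ell)$ is the full symmetric group. If $\deg V\ge2$, a general tangent line is *simple*: it has one double intersection point, and the others are simple. The local monodromy there is a transposition.

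Put $\Gamma=\partial\Omega$. Near a point where $\Gamma$ has definite second fundamental form, sufficiently tangential orbits advance by short steps in nearly constant direction, so they have $A_{k+1}\ne A_1$. If $\Omega$ is convex, the billiard map is analytic on a connected phase space, and this already proves the theorem. If $\Gamma$ has no algebraic point, Theorem B(b) applies.

So assume that $\Omega$ is not convex and that $\Gamma$ has an algebraic point. By analyticity and connectedness, $\Gamma$ lies in an irreducible projective hypersurface $V=\{P=0\}$.

**Lemma 8.** For every $j$ there are real lines $\ell^0,\dots,\ell^j$ with these properties. Each is obtained from the preceding one by a transversal reflection at a smooth point of $V$, and consecutive reflection points are distinct. The line $\ell^0$ is a simple tangent of $V$. Each of the other lines meets $V$ in $\deg V$ distinct complex points.

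*Proof.* We choose Euclidean coordinates $(x,w,y)\in\mathbb R\times\mathbb R^{n-2}\times\mathbb R$ in which $\Gamma$ is locally a graph
$$y=f(x,w),\qquad df(0)=0,\qquad f(x,0)=cx^p+\cdots,$$
with $c\ne0$ and $p\ge3$ odd. For $n=2$, take a point where the curvature changes sign.

For $n\ge3$ we can also arrange that $V$ is smooth at the origin, that $p=3$, and that the other intersections of the $x$-axis with $V$ are simple. To see this, recall that a compact connected hypersurface with everywhere semidefinite second fundamental form is convex [Sa]. So near some smooth point of $V$, a three-dimensional affine section of $\Gamma$ is a saddle surface. Let $\gamma$ be an asymptotic curve on it.

If $P'''(\gamma',\gamma',\gamma')\equiv0$, then differentiating $P'\gamma'=P''(\gamma',\gamma')=0$ gives $P'\gamma''=P''(\gamma',\gamma'')=0$. Hence $\gamma''\parallel\gamma'$, and $\gamma$ is a segment. This is impossible in a compact analytic hypersurface. So some tangent of $\gamma$ has contact of order exactly three. Take it as the $x$-axis; then $f_{xw}(0)\ne0$.

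The nearby lines $w=a'x+b'$, $y=ax+b$ having a triple point near the origin form a manifold. Its tangent space is given by $b=0$ and $a=f_{xw}(0)\cdot b'$. These variations displace the line in every normal direction at each point $x\ne0$, including infinity. If all these lines had a second multiple point, that point would be a tangency or would lie in the singular locus of $V$. In either case, for a general such line, the displacements there would lie in a hyperplane containing the line. So a general such line has no second multiple point, and we take it as the $x$-axis instead.

Now, for any $n$, substitute $(x,w,y)=(\epsilon X,\epsilon^pW,c\epsilon^pY)$. The hypersurface and the reflection law depend analytically on $\epsilon$. At $\epsilon=0$ the plane $W=0$ is invariant, the mirror is $Y=X^p$, and reflection at $X$ sends the slope $\alpha$ to $2pX^{p-1}-\alpha$.

The tangent at $X=-1$ crosses this curve at some $X_1>1$. By convexity on $X>0$, its successive reflections are chords joining points $X_1<X_2<\cdots$. By transversality, any finite part of this orbit persists for small $\epsilon$. We get analytic arcs of lines $\ell^i(\epsilon)$, with $\ell^0(\epsilon)$ tangent to $\Gamma$.

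For $n\ge3$ we are done. The three intersections of $\ell^i(\epsilon)$, $i\geq1$, near the origin correspond to the distinct numbers $X_i$, $X_{i+1}$ and $-X_i-X_{i+1}$, and the other intersections remain simple.

For $n=2$, put $r_i=X_{i+1}/X_i>1$ and $g(r)=1+r+\dots+r^{p-1}$. The reflection law reads $g(r_i)+g(1/r_{i-1})=2p$. Since $g(r)+g(1/r)>2p$ for $r>1$, the $r_i$ strictly decrease.

The $i$-th chord is $Y=\alpha_iX+\beta_i$ with $\beta_i<0<\alpha_i$. The number $\beta_i^{p-1}/\alpha_i^p$ determines $r_i$, so these numbers are distinct. The arcs $\ell^i(\epsilon)$, $i\ge1$, have leading terms $(c\alpha_i\epsilon^{p-1},c\beta_i\epsilon^p)$. They are therefore distinct curve germs at one point of the dual plane, and none is a straight line.

The lines having a multiple intersection with $V$ form the dual curve together with finitely many straight lines. So there is a last $i\geq0$ whose arc lies in this set, and that arc lies in the dual curve. Start the orbit there and take $\epsilon\ne0$ small. ∎

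**Proof of Theorem B(a).** A *path of length $j$* is a sequence $\ell_1,A_1,\ell_2,\dots,A_j,\ell_{j+1}$, defined over $\mathbb C(\ell_1)^{\rm alg}$, in which $A_i\in V$ reflects $\ell_i$ to $\ell_{i+1}$ and consecutive vertices are distinct. We claim that all paths of length $j$ are conjugate over $\mathbb C(\ell_1)$. This proves the theorem: our periodic family gives a path with $A_{k+1}=A_1$, while nearly tangential orbits give one with $A_{k+1}\ne A_1$.

For $j=1$ the claim holds because $V$ is irreducible. Assume it for $j$, and fix a path of length $j$. Put $X=(\ell_{j+1}\cap V)\setminus\{A_j\}$. It suffices to show that the stabilizer of the path acts transitively on $X$.

Over $\mathbb C(\ell_{j+1},A_j)$ the Galois group of $X$ is $\operatorname{Sym}(X)$. Adjoin all points of $\ell_j\cap V$, then all points of $\ell_{j-1}\cap V$, and so on down to $\ell_1\cap V$. Each step is a Galois extension, and the path is defined over the resulting field $E$. So the Galois group of $X$ over $E$ is subnormal in $\operatorname{Sym}(X)$.

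By the induction hypothesis we may compute this group on any path. Use the family of orbits near the orbit of Lemma 8, traversed backwards. Then $E$ consists of single-valued meromorphic germs at the simple tangent $\ell^0$, so the group contains a transposition. A subnormal subgroup of a symmetric group containing a transposition is the whole group. ∎

## 8. Periods at most five: Theorem C

An algebraic vertex of a real orbit lies on an irreducible hypersurface defined by a real polynomial. This property is preserved by field automorphisms over $\mathbb C$. We assume it for all algebraic mirrors in this section.

**Lemma 9.** Let $A_1,A_2,A_3$ be consecutive mirrors of a cycle, with $A_1\ne A_2$ and $A_2\ne A_3$. Then $F=\mathbb C(\ell_2)K_1K_2K_3$ does not contain $z$.

*Proof.* By (3) we may take $z=\sqrt{H(\ell_2)}$. Put $Z=\mathbb C(\ell_2)K_2$. It contains $\ell_3$. It does not contain $z$, since $Z=K_2(a)$ is a rational function field in the slope $a$ of $\ell_2$. Let $G=\operatorname{Gal}(Z^{\rm alg}/Z)$, and let $\chi(\sigma)=\sigma z/z=\pm1$.

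If $A_1$ is algebraic, let $V_1$ be its hypersurface and put $X_1=(\ell_2\cap V_1)\setminus\{A_2\}$. Define $V_3$ and $X_3$ in the same way, using $\ell_3$. We claim that
$$G\to\operatorname{Sym}(X_i)\times\{\pm1\}\quad\text{is onto.}\tag{8}$$
A general tangent line of an irreducible hypersurface of degree at least two is non-null and transversal to any other given irreducible hypersurface. Its monodromy therefore fixes $z$ and the other intersection. By uniform position, the Galois group over $\mathbb C(\ell)$ of $z$ and the intersections with distinct hypersurfaces is the full product. If $A_2$ is algebraic, (8) follows by taking its stabilizer. If $A_2$ is transcendental, (8) follows from Lemma 2.

If $A_1$ or $A_3$ is transcendental, the lemma follows from (8) and Proposition 7. Suppose both are algebraic. We need $\sigma\in G$ that fixes them and has $\chi(\sigma)=-1$.

Suppose $|X_1|\ge3$. Let $G_3$ be the kernel of the action on $X_3$. By (8) it contains some $\sigma$ with $\chi(\sigma)=-1$. If $\sigma$ acts trivially on $X_1$, we are done. Otherwise some commutator with $\sigma$ acts nontrivially on $X_1$, because $\operatorname{Sym}(X_1)$ has trivial center. So the image of $G_3\cap\ker\chi$ is a nontrivial normal subgroup of $\operatorname{Sym}(X_1)$, and hence is transitive. Use it to correct $\sigma$ so that $A_1$ is fixed. The case $|X_3|\ge3$ is symmetric.

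In the remaining case $V_1$ and $V_3$ have degree at most three. Take the valuation of $K_2(a)$ given by an irreducible factor of $1+|a|^2$. Its inertia group contains some $\sigma$ with $\chi(\sigma)=-1$. Since $\nu$ and $dx_0$ are non-null, $u$ and $\mu$ are units as in (∗). By (2) and (3), both $\ell_2$ and $\ell_3$ are good, so they reduce to generic null lines.

A generic null line meets $V_i$ only in simple points. At finite points this is a dimension count: $V_i$ is not null, so the null lines tangent to it or meeting its affine singular locus have dimension at most $2m-2$. A multiple point at infinity would force the top-degree part of its real equation to vanish, with its gradient, on the null cone. That part would then be divisible by $|x|^4$, which its degree forbids. Inertia fixes roots whose reductions are simple, so $\sigma$ fixes $A_1$ and $A_3$. ∎

**Proof of Theorem C.** We show by induction that every cycle with $k\le5$ vertices has length zero. This is trivial for $k\le1$. Two equal consecutive mirrors can be deleted without changing the length, so assume there are none. Let $F$ be as in Lemma 9. It contains $\ell_1,\dots,\ell_4$.

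Each vertex is the intersection of its two distinct lines. So for $k\le4$ the whole cycle is defined over $F$, and (∗∗) gives $L=0$.

Let $k=5$. The cycle is defined over $FK_4$. If $t_4$ is transcendental over $F$, then $z\notin FK_4$ by Lemma 2, and again $L=0$.

Otherwise the cycle is defined over $F^{\rm alg}$. Choose $\sigma\in\operatorname{Gal}(F^{\rm alg}/F)$ with $\sigma z=-z$. The cycle with vertices $\sigma A_j$ and unit vectors $-\sigma e_j$ has length $-L$. It shares $A_1,A_2,A_3$ and $e_1,\dots,e_4$ with the original cycle. Consequently
$$A_4,\quad A_5,\quad\sigma A_5,\quad\sigma A_4,$$
with incoming unit vectors $e_4,\ e_5,\ e_1,\ -\sigma e_5$, is a cycle with four vertices. Its length is the difference of the two lengths, namely $2L$. By the case $k=4$, $L=0$. ∎
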